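\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,width=15.5cm,top=3.5cm,bottom=3.5cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\ddbar}{\overline\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Td}{\widetilde}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Kodaira embedding theorems without group action]{Kodaira embedding theorems on pseudoconcave CR manifolds without group action, and the dual Kodaira problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact orientable locally embeddable CR manifold of dimension $2n-1$ whose Levi form has at least two eigenvalues of each sign. Let $L$ be a positive CR line bundle over $X$, and let $I_1$ be its Morse integral of index one. We prove that the CR sections of $K_X\otimes L^m$ embed $X$ into projective space whenever $m\geq m_0$ and $n!\,m^nI_1<1$. Here $m_0$ depends only on $n$ and on bounds for the local geometry, and not on the volume of $X$. In particular, $X$ is projective if $I_1$ vanishes or is small. Neither a group action nor a spectral gap is assumed.

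In Lorentzian signature $I_1$ is infinite, and we give a criterion of another kind. It rests on a dual form of Kodaira's theorem: a compact K\"ahler manifold is projective if the interior of its dual K\"ahler cone contains a rational class, and in particular if it contains a submanifold with ample normal bundle. This solves a problem of Oguiso and Peternell.
\end{abstract}

\maketitle \tableofcontents

\section{Introduction and statement of the main results}\label{s-intro}

Boutet de Monvel~\cite{BdM} proved that compact strongly pseudoconvex CR manifolds of dimension at least five embed into Euclidean space. If the Levi form takes both signs at every point, then all global CR functions are constant, and the natural target is projective space. The basic question is whether a positive CR line bundle produces such an embedding, as it does in Kodaira's theorem.

Marinescu~\cite{Ma} and Hsiao--Marinescu~\cite{HM12} obtained Morse inequalities in this setting, and with them criteria for the existence of many sections. Hsiao~\cite[Theorems 1.4 and 1.11]{Hs} showed that a positive line bundle always gives \emph{almost} CR embeddings, and that it gives a true CR embedding when the manifold and the bundle admit a transversal CR $S^1$ action. The later embedding theorems of Hsiao--Li--Marinescu~\cite{HLM}, Herrmann--Hsiao--Li~\cite{HHL} and Hsiao--Yang~\cite{HY} also require a transversal group action. Without symmetry there are embedding theorems for Levi-flat manifolds~\cite{OS,HM17}, and stability theorems for perturbations of an embedding that is already given~\cite{Pol,LT}. Some hypothesis beyond positivity is to be expected, in view of LeBrun's twistor CR manifolds~\cite{LeB} and of the neighbourhoods without meromorphic functions constructed by Pereira--Thom~\cite{PT}.

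The obstacle is that the curvature of a CR line bundle is not one Hermitian form but a pencil of them. In mixed signature this pencil always leaves the positive cone. Where it passes through index one it produces low energy $(0,1)$ forms, and these obstruct the correction of approximate sections. A group action removes the obstruction because it allows one to cut off the bad frequencies.

Our approach is to keep the obstruction and only to count it. If its dimension is small enough, then the CR sections realize all but a small fraction of the jets of order $\varepsilon k$ at any two points. This yields a birational projective model of the manifold. A vanishing theorem on that model then supplies the sections needed at \emph{every} point.

We turn to the statements, and refer to Section~\ref{s-prelim} for further terminology. Throughout, $X$ is a compact connected orientable CR manifold of dimension $2n-1$ satisfying condition $Y(0)$: the Levi form $\mathcal L_x$ has a positive and a negative eigenvalue at every $x\in X$. We assume that $X$ is locally embeddable. This is automatic if $X$ is real analytic~\cite{AF}, or if $\mathcal L_x$ has at least three eigenvalues of each sign~\cite{Cat}. Then $X$ is a real hypersurface in a complex manifold $W$ of dimension $n$, and every CR line bundle over $X$ extends holomorphically to a neighbourhood of $X$ (see~\cite{HN}). The canonical bundle of $X$ is $K_X=K_W|_X$.

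Let $(L,h^L)$ be a Hermitian CR line bundle with local weights $\phi$. As in~\cite{Hs}, its curvature at $x$ is the pencil $M^\phi_x-2s\mathcal L_x$, $s\in\R$, of Hermitian forms on $T^{1,0}_xX$. The bundle is \emph{positive} if each of these pencils contains a positive definite form. Let $\R_x(1)$ be the set of $s$ for which $M^\phi_x-2s\mathcal L_x$ is non-degenerate with exactly one negative eigenvalue. The Morse integral of index one is
\begin{equation}\label{e-I1}
I_1=I_1(X,L,h^L):=(2\pi)^{-n}\int_X\int_{\R_x(1)}\bigl|\det(M^\phi_x-2s\mathcal L_x)\bigr|\,ds\,dv_X(x).
\end{equation}
It is finite when $\mathcal L_x$ has at least two eigenvalues of each sign at every point.

\begin{defn}\label{d-geom}
Let $A\geq1$. We say that $(X,L,h^L)$ has \emph{local geometry bounded by $A$} if every $x\in X$ is the centre of a holomorphic chart $z:B_x\to\{|z|<1\}$ of $W$, with a holomorphic frame $e_x$ of $L$ over $B_x$, such that the following conditions hold. We write $B_x(r)=\{|z|<r\}$.
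\begin{enumerate}
\item[(a)] $X\cap B_x=\{\rho=0\}$, where $\|\rho\|_{C^3}\leq A$ and $|d\rho|\geq1/A$. On the complex tangent space at $x$, the form $(\rho_{j\bar l}(0))$ has an eigenvalue $\geq1/A$ and an eigenvalue $\leq-1/A$.
\item[(b)] $|e_x|_{h^L}=e^{-\phi}$, where $|z|^2/A\leq\phi\leq A|z|^2$ on $X\cap B_x$.
\item[(c)] If $0<r\leq1/A$ and $X\cap B_x(r)\cap B_{x'}(r)\neq\emptyset$, then $x'\in B_x(Ar)$.
\end{enumerate}
\end{defn}

Every positive CR line bundle has local geometry bounded by some $A$ (see Section~\ref{s-setup}). The number $A$ carries no information on the volume, the diameter or the topology of $X$.

\subsection{Main results: Kodaira embedding theorems under a curvature condition}

\begin{thm}\label{t-main}
For every $n$ and $A$ there is an integer $m_0=m_0(n,A)$ with the following property. Assume that the Levi form of $X$ has at least two eigenvalues of each sign at every point, and that $(X,L,h^L)$ has local geometry bounded by $A$. If
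\[
m\geq m_0\quad\text{and}\quad n!\,m^nI_1<1,
\]
then the CR sections of $K_X\otimes L^m$ define a CR embedding of $X$ into projective space. In particular, $X$ can be CR embedded into projective space as soon as $I_1<1/(n!\,m_0^n)$.
\end{thm}

\begin{cor}\label{c-main}
Let $L$ be a positive CR line bundle over $X$. If no form $M^\phi_x-2s\mathcal L_x$ is non-degenerate with exactly one negative eigenvalue, then the CR sections of $K_X\otimes L^m$ embed $X$ into projective space for all large $m$.
\end{cor}

\begin{rem}\label{r-pinch}
Let $\mu_1\geq\dots\geq\mu_{n-1}$ be the eigenvalues of $\mathcal L_x$ with respect to a positive member $R_x$ of the pencil, so that $\mu_1>0>\mu_{n-1}$. The form $R_x-2s\mathcal L_x$ acquires its first negative eigenvalue at $2s=1/\mu_1$, and its second at $2s=1/\mu_2$ if $\mu_2>0$. The situation for $s<0$ is symmetric. Hence the hypothesis of Corollary~\ref{c-main} says that $\mu_1=\mu_2$ and $\mu_{n-2}=\mu_{n-1}$ everywhere, and that of Theorem~\ref{t-main} is an integral pinching condition on these two pairs. The latter is an open condition.

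For the hyperquadric $\{|z'|^2=|z''|^2\}\subset\C\PP^{p+q+1}$ with the Fubini--Study metric, the $\mu_j$ take two values, with multiplicities $p$ and $q$. So $I_1=0$ for its transversal intersection with any projective submanifold of codimension at most $\min(p,q)-2$. Such intersections need not carry a group action. On the other hand, Theorem~\ref{t-main} does not contain \cite[Theorem 1.11]{Hs}, since a manifold with an $S^1$ action may have large $I_1$.
\end{rem}

We deduce Theorem~\ref{t-main} from a spectral statement which needs only condition $Y(0)$. Let $\ell_k$ be the number of eigenvalues in $(0,1]$, counted with multiplicity, of the Kohn Laplacian $\Box^{(0)}_{b,k}$ on sections of $L^k$.

\begin{thm}\label{t-spec}
There is an integer $m_0=m_0(n,A)$ with the following property. If $(X,L,h^L)$ has local geometry bounded by $A$, and if
\begin{equation}\label{e-hyp}
m\geq m_0\quad\text{and}\quad n!\,m^n\limsup_{k\to\infty}k^{-n}\ell_k<1,
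\end{equation}
then the CR sections of $K_X\otimes L^m$ define a CR embedding of $X$ into projective space.
\end{thm}

Thus a spectral gap is not needed. A small multiple of $k^n$ eigenvalues may be arbitrarily close to zero.

\subsection{Main results: the dual Kodaira problem and CR hypersurfaces of K\"ahler manifolds}

Suppose that the Levi form is Lorentzian, that is, non-degenerate with exactly one eigenvalue of one of the two signs. Then $I_1$ is infinite and Theorem~\ref{t-main} says nothing. The standard examples are twistor CR manifolds and boundaries of tubes around curves with positive normal bundle. In these examples positivity is carried by curves, so one needs a version of Kodaira's theorem for curve classes.

Oguiso and Peternell~\cite{OP1,OP2} asked whether a compact K\"ahler manifold must be projective if its dual K\"ahler cone has a rational interior point. They also asked this for manifolds containing a curve with ample normal bundle. They treated surfaces, following Huybrechts, and obtained partial results for threefolds. Lin~\cite{Lin} proved that the first hypothesis makes the Albanese torus projective, settled the Ricci-flat case, and went further in dimension three. We answer both questions in every dimension.

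\begin{thm}\label{t-dual}
Let $W$ be a compact connected K\"ahler manifold. Assume that there is $\gamma\in H_2(W,\Q)$ such that $\langle\sigma,\gamma\rangle=0$ for all $\sigma\in H^{2,0}(W)$, and $\langle\alpha,\gamma\rangle>0$ for every non-zero nef class $\alpha\in H^{1,1}(W,\R)$. Then $W$ is projective.
\end{thm}

\begin{thm}\label{t-normal}
Let $W$ be a compact connected K\"ahler manifold, and let $Z\subsetneq W$ be a compact complex submanifold of positive dimension with ample normal bundle. Then $W$ is projective.
\end{thm}

In particular, the boundary of a tube around such a $Z$ embeds into projective space. If instead $Z$ lies inside $X$, then its normal bundle $\C TX|_Z/(T^{0,1}X|_Z\oplus T^{1,0}Z)$ is intrinsic to $X$, and we obtain a necessary and sufficient condition. It applies to twistor CR manifolds, whose twistor lines have normal bundle $\mathcal O(1)\oplus\mathcal O(1)$.

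\begin{cor}\label{c-kahler}
Assume that $X$ contains a compact complex submanifold of positive dimension with ample normal bundle. Then $X$ can be CR embedded into projective space if and only if it is CR isomorphic to a real hypersurface in a compact K\"ahler manifold.
\end{cor}

The paper is arranged in the following way. Section~\ref{s-prelim} fixes the notation and states the known results on CR manifolds that we use. In Section~\ref{s-jets} we count the jets of CR sections, and in Section~\ref{s-model} we construct the projective model. Theorems~\ref{t-spec} and~\ref{t-main} are proved in Section~\ref{s-proof}. Section~\ref{s-dual} contains the proofs of Theorems~\ref{t-dual} and~\ref{t-normal} and of Corollary~\ref{c-kahler}. It is independent of Sections~\ref{s-jets}--\ref{s-proof}.

\section{Preliminaries}\label{s-prelim}

\subsection{Notation}
Let $\mathcal P_a$ be the space of polynomials of degree less than $a$ on $\C^n$, with the norm $|f|_\infty=\sup_{|z|<1}|f|$. For $p\in W$, let $J^a_p$ be the space of germs of holomorphic sections at $p$, modulo those vanishing to order at least $a$. Both spaces have dimension
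\[
N(a)=\binom{a+n-1}{n}\geq\frac{a^n}{n!}.
\]
We put $dd^c=\frac i\pi\partial\ddbar$, and normalize Lelong numbers so that $\log|z|$ has Lelong number one. The letter $C$ denotes constants independent of $k$.

\subsection{CR line bundles}\label{s-setup}
We use the conventions of~\cite{Hs}. A Hermitian metric on $\C TX$ is fixed, with volume form $dv_X$ and unit characteristic form $\omega_0$. On $T^{1,0}X$ we have
\[
\mathcal L(U,\overline V)=\tfrac1{2i}\langle[U,\overline V],\omega_0\rangle,\qquad
M^\phi(U,\overline V)=\langle U\wedge\overline V,d(\ddbar_b\phi-\partial_b\phi)\rangle .
\]
The members of the pencil $M^\phi_x-2s\mathcal L_x$ are exactly the restrictions to $T^{1,0}_xX$ of the forms $2\partial\ddbar\Td\phi$, where $\Td\phi$ runs over the smooth extensions of $\phi$ to $W$.

If $L$ is positive, we may therefore choose $\Td\phi$ with $\partial\ddbar\Td\phi>0$ on $T^{1,0}_xX$. After adding a large multiple of $\rho^2$, it is strictly plurisubharmonic near $x$. A change of frame removes the pluriharmonic part of its Taylor polynomial of order two. Taking rescaled small balls in a finite atlas, we obtain Definition~\ref{d-geom} for some $A$.

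We write $\|\cdot\|$ for the $L^2$ norm on $X$, and $H_k=H^0_b(X,L^k)$. By condition $Y(0)$, the operator $\Box^{(0)}_{b,k}$ is subelliptic. Its spectrum is discrete and its kernel $H_k$ consists of smooth sections~\cite{CS}.

\subsection{Holomorphic extension and Morse inequalities}

\begin{lem}\label{l-lewy}
Assume \textup{(a)} of Definition~\ref{d-geom}. For $0<r\leq1$ there is $r'=r'(n,A,r)\in(0,r)$ with the following property. Every smooth CR function $g$ on $X\cap B_x(r)$ agrees on $X\cap B_x(r')$ with a holomorphic function $\Td g$ on $B_x(r')$, and
\[
\sup_{B_x(r')}|\Td g|\leq C\|g\|_{L^2(X\cap B_x(r))},
\]
with $C$ independent of $g$.
\end{lem}

This is Lewy's extension theorem~\cite[Theorem 2.6.13]{Hor}, applied on both sides of $X$. The discs used in its proof have a size controlled by the bounds in (a), and they give $\sup|\Td g|\leq\sup_{X\cap B_x(r/2)}|g|$. The subelliptic estimate bounds the last quantity by the $L^2$ norm. We need uniformity in $A$ for $r'$ only, and not for $C$.

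It follows that the elements of all the spaces $H_k$ extend holomorphically to one neighbourhood of $X$. We do not distinguish them from their extensions.

\begin{thm}[{Hsiao--Marinescu~\cite[Theorem 1.1 and Section 5]{HM12}}]\label{t-HM}
We have $\dim H_k=O(k^n)$. If the Levi form has at least two eigenvalues of each sign at every point, then $\Box^{(1)}_{b,k}$ has at most $I_1k^n+o(k^n)$ eigenvalues in $[0,1]$.
\end{thm}

In~\cite{HM12} the pencil is written $M^\phi_x+s\mathcal L_x$, which accounts for an extra factor $\frac12$ there.

\section{Jets of CR sections at two points}\label{s-jets}

We begin with an interpolation operator of Kergin type, whose norm does not blow up when the two nodes collide. Let $T^a_pg\in\mathcal P_a$ denote the Taylor polynomial of $g$ at $p$.

\begin{lem}\label{l-interp}
Let $0<r\leq1$, $a\geq1$ and $|p|,|p'|<r/4$. There is a linear map $\mathcal R$, from the bounded holomorphic functions on $\{|z|<r\}$ to $\mathcal P_{2a}$, which is the identity on $\mathcal P_{2a}$ and is such that $g-\mathcal Rg$ vanishes to order at least $a$ at $p$ and at $p'$. Moreover,
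\[
|\mathcal Rg|_\infty+|T^a_pg|_\infty\leq(C_n/r)^{2a}\sup|g|,
\]
where $C_n>1$ depends only on $n$.
\end{lem}

\begin{proof}
Taylor's formula gives $g=T^a_pg+\sum_{|\alpha|=a}(z-p)^\alpha g_\alpha$, where
\[
g_\alpha(z)=\frac a{\alpha!}\int_0^1(1-t)^{a-1}(\partial^\alpha g)(p+t(z-p))\,dt .
\]
Put $\mathcal Rg=T^a_pg+\sum_{|\alpha|=a}(z-p)^\alpha T^a_{p'}g_\alpha$. Then $g-\mathcal Rg=\sum(z-p)^\alpha(g_\alpha-T^a_{p'}g_\alpha)$ has the required vanishing. If $g\in\mathcal P_{2a}$, then $g_\alpha\in\mathcal P_a$, so $\mathcal Rg=g$.

By Cauchy's estimates, $|g_\alpha|\leq(2\sqrt n/r)^a\sup|g|$ on $\{|z|<r/2\}$. A second application of these estimates at $p'$ gives the bound.
\end{proof}

In particular, $\mathcal P_{2a}\to J^a_p\oplus J^a_{p'}$ is onto when $p\neq p'$. Indeed, any pair of jets is attained by some polynomial, and we may apply $\mathcal R$ to it.

\begin{prop}\label{p-jets}
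There is $\varepsilon=\varepsilon(n,A)>0$ with the following property. If $(X,L,h^L)$ has local geometry bounded by $A$, then there are a connected neighbourhood $U$ of $X$ and an integer $k_0$ such that, for all $k\geq k_0$ and all $p\neq p'$ in $U$, the image of
\[
H_k\longrightarrow J^a_p\oplus J^a_{p'},\qquad a=\lfloor\varepsilon k\rfloor,
\]
has codimension at most $\ell_k$.
\end{prop}

\begin{proof}
Let $\Pi$ be the spectral projection of $\Box^{(0)}_{b,k}$ for the interval $[0,1]$. For every smooth section $u$,
\begin{equation}\label{e-spec}
\|u-\Pi u\|\leq\|\ddbar_bu\|.
\end{equation}
Furthermore, the condition $\Pi u\in H_k$ amounts to $\ell_k$ linear conditions on $u$.

For $0<R\leq1$, put $r(R)=r'(n,A,R/4A)$, with $r'$ as in Lemma~\ref{l-lewy}. Let $R_1=1$ and $R_2=r(R_1)/4A$. Choose $\varepsilon>0$ so that
\begin{equation}\label{e-eps}
2\varepsilon\log\frac{C_n}{r(R)}\leq\frac{R^2}{8A}\qquad\text{for }R=R_1,R_2.
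\end{equation}

Let $x\in X$ and $R\in\{R_1,R_2\}$. Fix $\chi\in C^\infty_0(B_x(R))$ equal to $1$ on $B_x(R/2)$. For a polynomial $f$, let $u_{x,f}$ be the restriction of $\chi fe_x^k$ to $X$. By (b),
\[
\|\ddbar_bu_{x,f}\|\leq Ce^{-kR^2/4A}|f|_\infty .
\]
Suppose that $u$ is a smooth section which equals $u_{x,f}$ on $X\cap B_x(R)$, and that $s=\Pi u$ belongs to $H_k$. On $X\cap B_x(R/4A)$, the function $s/e_x^k-f$ is CR, and $\phi\leq R^2/16A$. So \eqref{e-spec} and Lemma~\ref{l-lewy} give
\begin{equation}\label{e-close}
\sup_{B_x(r(R))}|s/e_x^k-f|\leq Ce^{kR^2/16A}\|\ddbar_bu\|.
\end{equation}

By compactness, it suffices to prove the assertion for $(p,p')$ in a neighbourhood, independent of $k$, of a given pair $(x,x')\in X\times X$. There are two cases.

\emph{Case I: $x'\in B_x(r(R_1)/4)$.} This includes $x'=x$. Take $R=R_1$, and let $p,p'\in B_x(r(R)/4)$ be close to $x$ and $x'$. The polynomials $f\in\mathcal P_{2a}$ for which $s_f:=\Pi u_{x,f}$ belongs to $H_k$ form a subspace $\mathcal P'$ of codimension at most $\ell_k$. For $f\in\mathcal P'$, Lemma~\ref{l-interp}, \eqref{e-close} and \eqref{e-eps} give
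\[
|\mathcal R(s_f/e_x^k)-f|_\infty\leq C\Bigl(\frac{C_n}{r(R)}\Bigr)^{2a}e^{-3kR^2/16A}|f|_\infty\leq Ce^{-kR^2/16A}|f|_\infty .
\]
For large $k$, the map $f\mapsto\mathcal R(s_f/e^k_x)$ is therefore injective on $\mathcal P'$. Its image has codimension at most $\ell_k$ in $\mathcal P_{2a}$. Since $\mathcal R$ preserves the two jets and $\mathcal P_{2a}\to J^a_p\oplus J^a_{p'}$ is onto, the assertion follows.

\emph{Case II: $x'\notin B_x(r(R_1)/4)$.} Take $R=R_2$. By (c), the sets $X\cap B_x(R)$ and $X\cap B_{x'}(R)$ are disjoint. For $(f,f')\in\mathcal P_a\oplus\mathcal P_a$, put $s=\Pi(u_{x,f}+u_{x',f'})$. On a subspace of codimension at most $\ell_k$ we have $s\in H_k$, and \eqref{e-close} holds there in both charts. Hence, for $p$ close to $x$ and $p'$ close to $x'$,
\[
|T^a_p(s/e_x^k)-f|_\infty+|T^a_{p'}(s/e_{x'}^k)-f'|_\infty\leq Ce^{-kR^2/16A}\bigl(|f|_\infty+|f'|_\infty\bigr).
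\]
So the pair of jets of $s$ depends injectively on $(f,f')$ in this subspace when $k$ is large. The assertion follows again.
\end{proof}

\section{A projective model}\label{s-model}

Put $m_0=\lceil4(n+1)/\varepsilon\rceil$, with $\varepsilon$ as in Proposition~\ref{p-jets}. In this section and the next we assume \eqref{e-hyp}. We fix a large integer $q$ and put $k=mq$, $a=\lfloor\varepsilon k\rfloor$ and $\ell=\ell_k$. Then
\begin{equation}\label{e-num}
\ell<\frac{q^n}{n!},\qquad a\geq3(n+1)q .
\end{equation}
Every later requirement that $q$ be large is independent of the points under consideration.

By Proposition~\ref{p-jets}, both $H_k$ and $H_{k+1}$ are non-zero. Choose a basis $s_0,\dots,s_N$ of $H_k$ and a non-zero $s'\in H_{k+1}$. Then $e=s'/s_0$ is a meromorphic section of $L$ over $U$. Consider the meromorphic map
\[
F=(s_0/e^k,\dots,s_N/e^k):U\dashrightarrow\C^{N+1}.
\]
Let $Y$ be the Zariski closure of its image. Since $U$ is connected, $Y$ is irreducible, and its function field $\mathcal K$ is a field of meromorphic functions on $U$.

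\begin{prop}\label{p-model}
The variety $Y$ has dimension $n$. Outside a proper analytic subset of $U$, the map $F$ is a biholomorphism onto an open subset of $Y$.
\end{prop}

\begin{proof}
We have $s_i/e^k=s_is_0^k/(s')^k$. So a polynomial of degree $j$ in the components of $F$, multiplied by $(s')^{jk}$, belongs to $H_{jk(k+1)}$. By Theorem~\ref{t-HM}, the Hilbert function of $Y$ is $O(j^n)$. Hence $\dim Y\leq n$.

Suppose that $F$ has rank less than $n$ everywhere. Choose a point $p$ where $e$ is a frame and the rank is maximal. In suitable coordinates at $p$, all the functions $s/e^k$, $s\in H_k$, depend on only $n-1$ variables. The image of $H_k$ in $J^a_p$ then has dimension $O(a^{n-1})$. But this dimension is at least $N(a)-\ell$, which contradicts \eqref{e-num} for large $q$. So $F$ has generic rank $n$, and $\dim Y=n$.

Remove from $U$ the zeros of $s_0s'$, the critical set of $F$ and the preimage of the singular locus of $Y$. On the remaining set, $F$ is a local biholomorphism to $Y$. Suppose that it takes the same value at two points $p\neq p'$. Then there is a biholomorphism $\theta$, from a neighbourhood of $p$ to a neighbourhood of $p'$, with $F\circ\theta=F$. The functions $s/e^k$ are invariant under $\theta$, so the jet of $s$ at $p$ determines its jet at $p'$. The image of $H_k$ in $J^a_p\oplus J^a_{p'}$ thus has codimension at least $N(a)>\ell$. This contradicts Proposition~\ref{p-jets}.
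\end{proof}

\section{The proof of the embedding theorems}\label{s-proof}

The sections of $L^k$ may still have base points on $X$, and $F$ may still contract subvarieties. We remove both defects by passing to the adjoint bundle. The idea of creating a pole by counting jets goes back to Demailly~\cite{D93} and Angehrn--Siu~\cite{AS}, and the extension from a single divisor follows the method of Kawamata and Shokurov (see~\cite{KM}). We use three classical facts.
\begin{itemize}
\item \emph{Zariski's lemma}~\cite[Lemma 2.45]{KM}. A discrete valuation of a function field of dimension $n$, whose residue field has transcendence degree $n-1$, is a multiple of the order along a prime divisor on a smooth projective model.
\item \emph{The Kawamata--Viehweg theorem}~\cite[Theorem 9.1.18]{Laz}. If $D$ is a nef and big $\Q$-divisor with simple normal crossing support on a projective manifold, then $H^1(K+\lceil D\rceil)=0$.
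\item \emph{Skoda's theorem}~\cite{Sk}. If all the Lelong numbers of a plurisubharmonic function $\psi$ are less than one, then $e^{-2\psi}$ is locally integrable.
\end{itemize}

\begin{prop}\label{p-adj}
Let $x\neq x'$ be points of $X$, and let $P$ be a non-zero homogeneous polynomial of degree $d\in\{0,1\}$. There is a holomorphic section $\tau$ of $K_W\otimes L^m$ over $U$ such that $\tau(x')=0$ and, in the chart at $x$,
\[
\tau=\bigl(P(z)+O(|z|^{d+1})\bigr)\,dz_1\wedge\dots\wedge dz_n\otimes e_x^m .
\]
\end{prop}

\begin{proof}
Near $x$ we write all sections in the frame $e_x$, and we abbreviate $dz=dz_1\wedge\dots\wedge dz_n$. Let $\widehat U$ be the blow-up of $U$ at $x$, with exceptional divisor $E\cong\PP^{n-1}$.

\emph{Step 1: two linear systems.} Let
\[
T=\{s\in H_k;\ \ord_{x'}s\geq a\}.
\]
By Proposition~\ref{p-jets}, the image of $T$ in $J^a_x$ has codimension at most $\ell$. For $j<a$, let $T_j$ be the space of Taylor terms of degree $j$ at $x$ of those $s\in T$ with $\ord_xs\geq j$. Let $\kappa_j$ be the codimension of $T_j$ in the space of homogeneous polynomials of degree $j$. Then
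\begin{equation}\label{e-kappa}
\sum_{j<a}\kappa_j\leq\ell<\frac{q^n}{n!}.
\end{equation}

Let $b_0$ be the least order at $x$ of an element of $T$. Since $N(q)>\ell$, we have $b_0<q$. By \eqref{e-kappa}, there is an integer $b$ with
\[
(n+1)q\leq b\leq2(n+1)q,\qquad\kappa_b<\frac{q^{n-1}}{(n-1)!}.
\]
Put $S=\{s\in T;\ \ord_xs\geq b\}$. We record three properties.

(i) \emph{The linear system $T_b$ has multiplicity less than $q$ at every point of $E$.} Indeed, vanishing to order $q$ at a point imposes $\binom{q+n-2}{n-1}>\kappa_b$ independent conditions on forms of degree $b$.

(ii) \emph{The rational map defined by $T_b$ on $E$ is generically finite.} Suppose not. Near a general point, the quotients $g/g_0$ with $g,g_0\in T_b$ depend on at most $n-2$ coordinates. A non-zero form $g$ vanishes to order at most $b$ there, so $\dim T_b=O(q^{n-2})$. For large $q$, this contradicts $\dim T_b\geq b^{n-1}/(n-1)!-\kappa_b$.

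(iii) \emph{$S$ contains a non-zero element of order greater than $b$ at $x$.} Otherwise $T_j=0$ for $b<j<a$. By \eqref{e-num} there are at least $q$ such values of $j$, and each has $\kappa_j\geq q^{n-1}/(n-1)!$. This contradicts \eqref{e-kappa}.

Since $b_0/q<1\leq n+d\leq b/q$, there are rational numbers $c_0\geq0$ and $c_1>0$ with
\begin{equation}\label{e-c}
c_0+c_1=\frac1q=\frac mk,\qquad c_0b_0+c_1b=n+d .
\end{equation}

\emph{Step 2: the divisor $E$ on a projective model.} Restrict the valuation $\ord_x=\ord_E$ to $\mathcal K$. By (ii), its residue field has transcendence degree $n-1$. Zariski's lemma gives a smooth projective model $\Td Y$ of $Y$ and a prime divisor $\Td E\subset\Td Y$ such that the meromorphic map $\widehat U\dashrightarrow\Td Y$ sends $E$ onto $\Td E$.

Let $\delta$ be the degree of $E\dashrightarrow\Td E$, and let $r$ be the ramification index along $E$. An open set of points near $\Td E$ then has at least $r\delta$ preimages in $\widehat U$. By Proposition~\ref{p-model}, $r=\delta=1$. So $E\dashrightarrow\Td E$ is birational, and $\widehat U\dashrightarrow\Td Y$ is a local biholomorphism at the general point of $E$.

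For a basis $(t_i)$ of $T$, put $|T|=(\sum|t_i|^2)^{1/2}$ in any local frame. Then $\|T\|=|T|/|e|^k$ is a function on $\Td Y$. Let
\[
B_T=\sum_D\min_i\ord_D(t_i/e^k)\,D,
\]
where $D$ runs over the prime divisors of $\Td Y$. Define $|S|$, $\|S\|$ and $B_S$ in the same way. After further blow-ups, we may assume the following.
\begin{itemize}
\item The functions $t/e^k$ generate $\mathcal O(-B_T)$ for $t\in T$, and generate $\mathcal O(-B_S)$ for $t\in S$.
\item The union of $\Td E$ and the supports of $B_T$ and $B_S$ has simple normal crossings.
\end{itemize}
In particular, $-B_T$ and $-B_S$ are nef.

By (ii), there are $n-1$ quotients of elements of $S$ whose restrictions to $\Td E$ are algebraically independent. By (iii), there is another quotient which is non-zero and vanishes on $\Td E$. These $n$ functions are algebraically independent, so $-B_S$ is big. Put
\[
B=c_0B_T+c_1B_S=\sum_D\lambda_DD .
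\]
Then $-B$ is nef and big. By \eqref{e-c}, the coefficient $\lambda_{\Td E}=n+d-m\ord_xe$ is an integer.

\emph{Step 3: extension from $\Td E$.} Let $\mathcal M=\mathcal O(K_{\Td Y}-\lfloor B\rfloor+\Td E)$. Its sections are the rational $n$-forms $\alpha$ with $\operatorname{div}\alpha\geq\lfloor B\rfloor-\Td E$. The Kawamata--Viehweg theorem gives $H^1(\Td Y,\mathcal M(-\Td E))=0$. Hence
\begin{equation}\label{e-onto}
H^0(\Td Y,\mathcal M)\longrightarrow H^0(\Td E,\mathcal M|_{\Td E})\quad\text{is onto}.
\end{equation}

The meromorphic form $\sigma=e^{-m}P\,dz$ has order $d+n-1-m\ord_xe=\lambda_{\Td E}-1$ along $E$. Divide it by a rational form which generates $\mathcal M$ at the general point of $\Td E$. The quotient restricts to a meromorphic, hence rational, function on $E\cong\PP^{n-1}$. By Step 2, $\sigma$ therefore defines a rational section $\bar\sigma$ of $\mathcal M|_{\Td E}$. We claim that $\bar\sigma$ is regular.

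By \eqref{e-c}, the powers of $e$ cancel in the density
\[
\Theta=|\sigma|^2\|T\|^{-2c_0}\|S\|^{-2c_1}=|P|^2|T|^{-2c_0}|S|^{-2c_1}|dz|^2 .
\]
In coordinates $z=y\cdot(1,u)$ on $\widehat U$, we have $\Theta=\Theta_0(y,u)\,|dy/y|^2|du|^2$, again by \eqref{e-c}. Here $\Theta_0$ is continuous at the general point of $E$. The density $\Theta_0(0,u)|du|^2$ on $E$ does not depend on the coordinates, and
\[
\Theta_0(0,u)=\bigl(|P|^2\,|T_{b_0}|^{-2c_0}\,|T_b|^{-2c_1}\bigr)(1,u)
\]
for suitable spanning sets of $T_{b_0}$ and $T_b$. By (i) and the inequality $b_0<q$, the function $c_0\log|T_{b_0}|+c_1\log|T_b|$ has Lelong numbers less than $(c_0+c_1)q=1$. By Skoda's theorem, the density has finite mass on $E$.

Now compute the same density on $\Td E$. Take local coordinates $(y,u)$ adapted to the normal crossing divisor, with $\Td E=\{y=0\}$, and let $y_D$ be the coordinate defining $D$. Let $g(u)$ be the coefficient of $\bar\sigma$ in a local frame of $\mathcal M$. The density is comparable to
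\[
|g(u)|^2\prod_{D\neq\Td E}|y_D|^{-2(\lambda_D-\lfloor\lambda_D\rfloor)}\,|du|^2 .
\]
Since $E\dashrightarrow\Td E$ is birational, it has finite mass. So the rational function $g$ is locally square integrable, and hence regular. This proves the claim.

By \eqref{e-onto}, there is $\alpha\in H^0(\Td Y,\mathcal M)$ which restricts to $\bar\sigma$. Put $\tau=e^mF^*\alpha$. This is a meromorphic section of $K_W\otimes L^m$ over $U$, and
\begin{equation}\label{e-lead}
\ord_E(\tau-P\,dz)>d+n-1 .
\end{equation}

\emph{Step 4: $\tau$ is holomorphic.} Since $S\subset T$, we have $B\geq q^{-1}B_T$. The inequality is strict along $\Td E$, because $b>b_0$ and $c_1>0$. It follows that, for every prime divisor $D$, including $\Td E$,
\[
\ord_D\alpha>q^{-1}\ord_DB_T-1 .
\]
As $B_T$ has normal crossings, $\int_{\Td Y}|\alpha|^2\|T\|^{-2/q}<\infty$. By Proposition~\ref{p-model}, the map $F$ is injective outside a null set. Therefore
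\begin{equation}\label{e-L2}
\int_U|\tau|^2|T|^{-2/q}<\infty ,
\end{equation}
where the integrand does not depend on the local frame of $L$.

The function $|T|$ is locally bounded, so $\tau$ is locally square integrable, and hence holomorphic. Now \eqref{e-lead} says that $\tau$ has the required expansion at $x$. In coordinates $w$ centred at $x'$, we have $|T|^{2/q}\leq C|w|^{2a/q}$, and $a/q\geq n$. So \eqref{e-L2} forces $\tau(x')=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-spec}]
By condition $Y(0)$, the space $H^0_b(X,K_X\otimes L^m)$ is finite dimensional, and its elements extend holomorphically near $X$. Proposition~\ref{p-adj} with $d=0$ shows that they have no common zero on $X$ and that they separate the points of $X$. With $d=1$, it shows that the resulting holomorphic map is an immersion at every point of $X$. This map therefore embeds a neighbourhood of $X$ in $W$, and its restriction to $X$ is a CR embedding.
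\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main} and Corollary~\ref{c-main}]
For $\mu>0$, the operator $\ddbar_b$ maps the $\mu$-eigenspace of $\Box^{(0)}_{b,k}$ injectively into the $\mu$-eigenspace of $\Box^{(1)}_{b,k}$. By Theorem~\ref{t-HM}, $\ell_k\leq I_1k^n+o(k^n)$. So Theorem~\ref{t-main} follows from Theorem~\ref{t-spec}.

Under the hypothesis of Corollary~\ref{c-main}, we have $I_1=0$. By Remark~\ref{r-pinch}, the Levi form also has at least two eigenvalues of each sign. So Theorem~\ref{t-main} applies to every $m\geq m_0$.
\end{proof}

\section{The dual Kodaira problem}\label{s-dual}

In this section $W$ is a compact connected K\"ahler manifold of dimension $n\geq2$, and $\omega$ is a fixed K\"ahler class. We also fix a norm on $H^2(W,\C)$.

\subsection{The proof of Theorem~\ref{t-dual}}
We attach a K\"ahler class to $\gamma$ by a variational problem. Related problems on the nef cone were used by Lehmann--Xiao~\cite{LX}. Here we include a logarithmic barrier for every subvariety, so that the maximum cannot lie on the boundary of the cone. We rely on the theorem of Demailly--P\u{a}un~\cite{DP}: \emph{a nef class $\alpha$ is K\"ahler if $\int_V\alpha^{\dim V}>0$ for every irreducible subvariety $V$ of positive dimension.}

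\emph{Step 1: a maximum in the K\"ahler cone.} The irreducible subvarieties of positive dimension have only countably many homology classes. Choose a representative of each, say $V_0=W,V_1,V_2,\dots$. Put $p_j=\dim V_j$, and define
\[
P_j(\alpha)=\int_{V_j}\alpha^{p_j}\quad(\alpha\in H^2(W,\C)),\qquad
f(\alpha)=\sum_j2^{-j}\log\frac{P_j(\alpha)}{P_j(\omega)}-\langle\alpha,\gamma\rangle .
\]
If $\alpha$ is nef, then so is $C|\alpha|\omega-\alpha$, for a fixed constant $C$. Hence $0\leq P_j(\alpha)/P_j(\omega)\leq(C|\alpha|)^{p_j}$. The hypothesis on $\gamma$ gives $\langle\alpha,\gamma\rangle\geq c|\alpha|$ on the nef cone, with $c>0$.

So $f$ is an upper semicontinuous function from the nef cone to $[-\infty,\infty)$, which tends to $-\infty$ at infinity. As $f(\omega)$ is finite, $f$ has a finite maximum at some nef class $\alpha_0$. Then $P_j(\alpha_0)>0$ for all $j$, and so $\alpha_0$ is K\"ahler.

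\emph{Step 2: $\alpha_0$ is a non-degenerate critical point in $H^2(W,\R)$.} Represent $\alpha_0$ by a K\"ahler form, and any $\beta\in H^2(W,\C)$ by its harmonic form. A pointwise estimate on the regular part of $V_j$ gives
\[
\Bigl|\frac{P_j(\alpha_0+\beta)}{P_j(\alpha_0)}-1\Bigr|\leq C|\beta|\qquad(|\beta|\leq1),
\]
with $C$ independent of $j$. So the series for $f$ converges uniformly on a complex neighbourhood of $\alpha_0$, and it may be differentiated term by term.

The differential $df(\alpha_0)$ vanishes on $H^{1,1}$, by maximality. It vanishes on $H^{2,0}\oplus H^{0,2}$ for reasons of type and by the hypothesis on $\gamma$. The Hessian of $f$ at $\alpha_0$ is $Q=\sum_j2^{-j}Q_j$. Writing $p=p_j$ and $V=V_j$, we have
\[
Q_j(\beta,\beta)=p(p-1)\frac{\int_V\beta^2\alpha_0^{p-2}}{\int_V\alpha_0^p}-p^2\Bigl(\frac{\int_V\beta\,\alpha_0^{p-1}}{\int_V\alpha_0^p}\Bigr)^2,
\]
where the first term is absent if $p=1$. The spaces $H^{1,1}$ and $H^{2,0}\oplus H^{0,2}$ are orthogonal for $Q$.

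Let $\beta$ be real of type $(1,1)$. If $p\geq2$, the Hodge index theorem gives
\[
\int_V\beta^2\alpha_0^{p-2}\cdot\int_V\alpha_0^p\leq\Bigl(\int_V\beta\,\alpha_0^{p-1}\Bigr)^2 .
\]
For singular $V$, one applies it on a K\"ahler resolution to small K\"ahler perturbations of $\alpha_0$, and passes to the limit. Thus $Q_j(\beta,\beta)\leq0$ for all $j$. By the Hodge--Riemann relations on $W$, we have $Q_0(\beta,\beta)<0$ if $\beta\neq0$.

Next let $\beta=\sigma+\bar\sigma$, with $\sigma$ a holomorphic $2$-form. Then $Q_j(\beta,\beta)$ is a non-negative multiple of $\int_V\sigma\wedge\bar\sigma\wedge\alpha_0^{p-2}\geq0$. Moreover, $Q_0(\beta,\beta)>0$ if $\sigma\neq0$. Hence $Q$ is non-degenerate on $H^2(W,\R)$.

\emph{Step 3: rationality.} Let $\mathfrak g$ be the space of endomorphisms $D$ of $H^2(W,\R)$ such that
\begin{equation}\label{e-lie}
dP_j(\alpha)(D\alpha)=0\quad\text{and}\quad\langle D\alpha,\gamma\rangle=0\qquad\text{for all }\alpha\text{ and all }j.
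\end{equation}
The polynomials $P_j$ and the class $\gamma$ are rational. So \eqref{e-lie} is a system of linear equations on $D$ with rational coefficients, and $\mathfrak g$ is spanned by rational endomorphisms. Consequently the subspace
\[
\mathcal N=\bigcap_{D\in\mathfrak g}\ker D
\]
is defined over $\Q$.

For $D\in\mathfrak g$, we have $df(\alpha)(D\alpha)=0$ for all $\alpha$ near $\alpha_0$. Differentiating at the critical point $\alpha_0$, we get $Q(\beta,D\alpha_0)=0$ for all $\beta$. So $D\alpha_0=0$. This shows that $\alpha_0\in\mathcal N$.

Finally, let $D_0$ be the real endomorphism which acts on $H^{r,s}$ as multiplication by $i(r-s)$. Integration over $V_j$ sees only the component of type $(p_j,p_j)$. So the $P_j$ are invariant under $\exp(tD_0)$, and the same is true of $\gamma$. Hence $D_0\in\mathfrak g$, and $\mathcal N\subset\ker D_0=H^{1,1}(W,\R)$.

The rational points of $\mathcal N$ close to $\alpha_0$ are therefore rational K\"ahler classes. By Kodaira's theorem, $W$ is projective. \qed

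\subsection{The proof of Theorem~\ref{t-normal}}
We may assume that $Z$ is connected. Let $N$ be its normal bundle. Since $\det N$ is ample, $Z$ is projective. Let $H$ be a very ample line bundle on $Z$, and let $\gamma$ be the class of a curve in $Z$ cut out by $\dim Z-1$ general members of $|H|$. By Theorem~\ref{t-dual}, it suffices to show that a nef class $\alpha$ with $\langle\alpha,\gamma\rangle=0$ is zero. For projective $W$, this type of statement is due to Ottem~\cite{Ott}. We adapt his comparison of growth rates, with Lelong numbers in place of sections.

Suppose that $\alpha\neq0$, and fix $x\in Z$. The nef class $\alpha|_Z$ has degree zero with respect to $H$, so $\alpha|_Z=0$. Let $t>0$ be small.

\emph{A lower bound for Lelong numbers.} We use Demailly's mass concentration~\cite[Section 6]{D93}. The K\"ahler class $\beta=\alpha+t\omega$ satisfies
\[
\int_W\beta^n\geq nt^{n-1}\int_W\alpha\,\omega^{n-1},
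\]
and the last integral is positive. So there is $c>0$, independent of $t$, such that $\lambda=ct^{1-1/n}$ satisfies $\lambda^n<\int_W\beta^n$.

On a coordinate ball centred at $x$, let $g_\eta$ be a regularized maximum of $\log|z|$ and $\log\eta$. The form $(dd^cg_\eta)^n$ has mass one and is supported near $x$. By Yau's theorem~\cite{Yau}, the class $\beta$ contains a K\"ahler form $\beta+dd^c\varphi_\eta$, with $\sup\varphi_\eta=0$, whose $n$-th power is at least $\lambda^n(dd^cg_\eta)^n$. The comparison principle on the ball gives $\varphi_\eta\leq\lambda g_\eta+C_t$, with $C_t$ independent of $\eta$. Letting $\eta\to0$ along a subsequence, we obtain a positive current in $\beta$ with Lelong number at least $\lambda$ at $x$.

By Demailly's regularization theorem~\cite{D92}, the class $\alpha+2t\omega$ then contains a positive current $\Theta$ with analytic singularities whose Lelong number satisfies
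\begin{equation}\label{e-lower}
\nu(\Theta,x)\geq\tfrac12ct^{1-1/n}.
\end{equation}

\emph{An upper bound.} Let $\pi$ be the blow-up of $Z$, which is the identity if $Z$ is a divisor. Let $E=\pi^{-1}(Z)$ and $\xi=c_1(\mathcal O(-E)|_E)$.

We first check that $\xi$ is not pseudoeffective. For small rational $\delta>0$ and sufficiently divisible $j$, the bundle $S^jN\otimes H^{-j\delta}$ is ample~\cite[Section 6.2]{Laz}. Its dual therefore has no non-zero section, and so $\xi+\delta\pi^*H$ is not big. But $\xi+\mu\pi^*H$ is ample for large $\mu$. If $\xi$ were pseudoeffective, then the convex combination $\xi+\delta\pi^*H$ of these two classes would be big.

The pseudoeffective cone is closed. Hence there is $c'>0$ such that $\xi+s\pi^*\omega$ is not pseudoeffective on $E$ for $0\leq s\leq c'$.

Write $\pi^*\Theta=\nu_0[E]+\Theta'$, where $\nu_0\geq0$ and the polar set of $\Theta'$ does not contain $E$. Since $\alpha|_Z=0$, the positive current $\Theta'|_E$ lies in the class $2t\pi^*\omega+\nu_0\xi$. Hence $\nu_0\leq2t/c'$. So $\Theta'|_E$ has mass $O(t)$, and all its Lelong numbers are $O(t)$.

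Lelong numbers do not decrease under pull-back or restriction. Thus, for $y\in\pi^{-1}(x)$,
\[
\nu(\Theta,x)\leq\nu_0+\nu(\Theta',y)\leq\nu_0+\nu(\Theta'|_E,y)=O(t).
\]
This contradicts \eqref{e-lower} for small $t$. \qed

\subsection{The proof of Corollary~\ref{c-kahler}}
Suppose that $X$ is a hypersurface in a compact K\"ahler manifold. By Theorem~\ref{t-normal}, that manifold is projective, and so $X$ embeds into projective space.

Conversely, suppose that $X$ is CR embedded in $\C\PP^N$. By Lemma~\ref{l-lewy}, the embedding extends to a holomorphic embedding of a connected neighbourhood $U$ of $X$ in its ambient complex manifold. By Theorem~\ref{t-HM}, applied to $\mathcal O(1)|_X$, the Zariski closure $Y$ of $U$ has dimension $n$. The inclusion of $U$ lifts to an open embedding into the smooth locus of the normalization of $Y$. Take a projective resolution of this normalization which is an isomorphism over the smooth locus. It contains $X$ as a real hypersurface. \qed

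\end{document}
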